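\documentclass[12pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Open problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lev}{lev}

\title[Positivity and $k$-Littlewood-Richardson coefficients]{Positivity determines the $k$-Littlewood-Richardson coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $k$-Schur functions form, up to scaling, the only homogeneous basis of $\R[h_1,\ldots,h_k]$ that is closed under multiplication by $k$-rectangles and has nonnegative structure constants. This comes from a theorem valid in all Lie types: up to scaling, the Schubert basis is the only homogeneous basis of the quantum cohomology ring of $G/B$, over the quantum parameters, with nonnegative structure constants. Nothing is assumed about the classical limit of the basis. In particular, we prove the 1997 conjecture of Fomin, Gelfand, and Postnikov that quantum Schubert polynomials are determined by positivity. We also prove the more general conjecture of Buch and Wang for all partial flag varieties of type A.
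\end{abstract}

\maketitle

\section{Introduction} \label{intro}

In 2003, Lapointe, Lascoux, and Morse \cite{LLM03} introduced $k$-Schur functions in order to refine Macdonald positivity. At $t=1$, the only case considered here, they form a basis of the ring $\Lambda_k=\R[h_1,\ldots,h_k]$. Lam \cite{Lam08} identified them with the Schubert classes in the homology of the affine Grassmannian. By the work of Peterson and of Lam and Shimozono \cite{LS10,LS12}, their structure constants, the \emph{$k$-Littlewood-Richardson coefficients}, are the Gromov-Witten invariants of the complete flag variety. In particular, they are nonnegative.

\medskip

The central problem of the theory is to describe these numbers. Konvalinka \cite{Kon15} proposed a description in terms of residue tables, and treated multiplication by $k$-rectangles and by $k$-rectangles with a cell removed. A general counting rule is not known even for the classical Schubert structure constants that occur among them (see \cite{Yu26,HY26} for recent progress), and we do not give one. We obtain a characterization instead: the $k$-Littlewood-Richardson coefficients are \emph{determined} by being nonnegative.

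\medskip

A statement of this kind was conjectured in 1997 by Fomin, Gelfand, and Postnikov \cite[\S 9]{FGP97}. They predicted that the quantum Schubert polynomials give the only homogeneous basis of the quantum cohomology ring of the flag variety that has nonnegative structure constants and specializes to the Schubert polynomials at $q=0$. They proved this under an additional axiom concerning the quantum elementary polynomials. Buch and Wang \cite{BW21} answered a question of Fulton by proving the analogous statement for Grassmannians, and conjectured it for every flag variety $G/P$ of simply laced type. To the best of our knowledge, both conjectures have remained open.

\medskip

We prove the conjecture of Fomin, Gelfand, and Postnikov, in every Lie type and in a much stronger form: the hypothesis about $q=0$ can be dropped (Theorem \ref{flags}). So the graded ring, with its quantum parameters, determines the Schubert basis up to scaling, and with it the \emph{classical} Schubert structure constants. For $k$-Schur functions, we show that the $k$-rectangle property and nonnegativity are a complete set of axioms (Theorem \ref{kschur}). Finally, we prove the conjecture of Buch and Wang in type A (Theorem \ref{partial}).

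\medskip

Two small examples show what is involved.

\begin{example} \label{ex1}
The $3$-rectangles are $s_{111}$, $s_{22}$, and $s_3$. Let us try to replace the $3$-Schur function $s_{21}$ by $t=s_{21}+as_{111}+bs_3$. We have
\begin{gather*}
s_1s_{11}=t+(1-a)s_{111}-bs_3,\qquad s_1s_2=t-as_{111}+(1-b)s_3,\\
s_1t=s_{22}+s^{(3)}_{211}+as^{(3)}_{1111}+bs^{(3)}_{31}.
\end{gather*}
The first two products require $a,b\le 0$, and the third requires $a,b\ge0$. One might hope to absorb the negative terms by changing $s^{(3)}_{211}$ and other basis elements as well. Theorem \ref{kschur} says that no such repair succeeds, for any $k$. Rectangles are needed in the statement, since the basis $\{h_\lambda\}$ also has nonnegative structure constants.
\end{example}

\begin{example} \label{ex2}
The quantum cohomology ring of the variety of flags in $\mathbb C^3$ is generated by $D_1,D_2$ of degree $1$ and $q_1,q_2$ of degree $2$, with relations
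$$D_1^2-D_1D_2+D_2^2=q_1+q_2,\qquad D_1^3=q_1(D_1+D_2).$$
Its Schubert basis is $1$, $D_1$, $D_2$, $D_1^2-q_1$, $D_2^2-q_2$, $D_2(D_1^2-q_1)$. At $q=0$, positivity is far from determining this basis: the structure constants stay nonnegative if we replace $D_2$ by $y=D_2+aD_1$ for any $a>0$. But in the quantum ring, $D_1(D_1^2-q_1)=q_1y-aq_1D_1$.
\end{example}

The main observation behind the proof is that a subspace that is spanned by nonnegative vectors and cut out by nonnegative functionals is spanned by basis elements. This forces every positive basis to respect certain filtrations, which are due to Leung and Li \cite{LL10,LL12}. On the associated graded space, multiplication by a divisor is a square root of a quantum parameter, so it has to permute the basis. The permutation lowers degrees in the manner of the ``quantum to classical'' reduction of \cite{LL12}, and induction does the rest. For partial flag varieties, we follow Buch and Wang in using the Seidel class.

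\medskip

The paper is organized as follows. Section \ref{background} collects the background, and Section \ref{results} states the results. In Section \ref{filtrations}, we study the filtrations, and in Section \ref{rigidity}, we use them to treat $G/B$. Section \ref{application} contains the application to $k$-Schur functions, and Section \ref{sec:partial} deals with partial flag varieties. Open problems are in Section \ref{further}. Three technical lemmas are proved in Section \ref{proofs}.

\medskip

A reader interested only in the conjecture of Fomin, Gelfand, and Postnikov should:
\begin{itemize}
\item read Lemmas \ref{coordinate} and \ref{monomial}, and formulas \eqref{chevalley} and \eqref{duality};
\item read Section \ref{filtrations};
\item read Theorem \ref{core} and Corollary \ref{monk}.
\end{itemize}

\section{Positive bases, $k$-Schur functions, and quantum Schubert classes} \label{background}

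\subsection{Basic terminology}

Vector spaces are real. Fix a basis $\cB$ of a vector space. A vector, a linear functional, or a linear operator is \emph{nonnegative} if its coordinates, its values on $\cB$, or its matrix entries are nonnegative. It is \emph{one-signed} if either it or its negative is nonnegative. Compositions of one-signed maps are one-signed, and one-signed operators preserve one-signed vectors. A \emph{coordinate subspace} is a subspace spanned by a subset of $\cB$. Two bases are \emph{proportional} if each element of one is a scalar multiple of an element of the other. For an algebra over a polynomial ring, a basis has \emph{nonnegative structure constants} if these are polynomials with nonnegative coefficients.

\begin{lemma} \label{coordinate}
If a subspace $U$ is spanned by one-signed vectors and is the common kernel of a family of one-signed functionals, then it is a coordinate subspace.
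\end{lemma}
\begin{proof}
When a one-signed functional is evaluated on a one-signed vector $u$, there is no cancellation. So if it vanishes on $u$, it vanishes on each basis element that occurs in $u$. For $u \in U$, all these basis elements therefore lie in $U$.
\end{proof}

\begin{lemma} \label{monomial}
If an invertible operator $T$ and its inverse are both one-signed, then $T$ permutes $\cB$ up to scalars.
\end{lemma}
\begin{proof}
Write $Tb=\sum c_ib_i$ with $c_i\neq0$. There is no cancellation in $b=\sum c_iT^{-1}b_i$, so each $T^{-1}b_i$ is a multiple of $b$. As $T^{-1}$ is injective, there is only one $i$.
\end{proof}

We also need the Perron-Frobenius theorem \cite[\S 8.4]{HJ13}: an irreducible nonnegative matrix other than the $1\times1$ zero matrix has positive spectral radius, and its eigenvalues of maximal modulus are simple roots of the characteristic polynomial.

\subsection{$k$-Schur functions}

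The $k$-Schur functions $s^{(k)}_\lambda$, indexed by partitions with parts at most $k$, form a homogeneous basis of $\Lambda_k$ with nonnegative structure constants \cite{LM07,Lam08}. They are \emph{monic}, by which we mean that the lexicographically smallest $h_\mu$ that occurs has coefficient $1$.

\medskip

For $1\le l\le k$, let $R_l$ be the Schur function of the \emph{$k$-rectangle} $l^{k+1-l}$, and let $R'_l$ be the Schur function of this rectangle with its corner removed. Put $R_0=R_{k+1}=1$ and $R^m=R_1^{m_1}\cdots R_k^{m_k}$. By \cite[Theorem 40]{LM07}, see also \cite[\S 6]{Kon15},
$$R_l\,s^{(k)}_\lambda=s^{(k)}_{\lambda\cup l^{k+1-l}}.$$
Call $\lambda$ \emph{$k$-irreducible} if it has at most $k-l$ parts equal to $l$ for every $l$. It follows that $\R[R_1,\ldots,R_k]$ is a polynomial ring, and that the $s_\lambda^{(k)}$ with $\lambda$ $k$-irreducible form a basis of $\Lambda_k$ over it. There is a unique largest $k$-irreducible partition. We denote it by $\kappa$; its size is $\binom{k+1}3$.

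\subsection{Quantum Schubert classes}

Let $G$ be a simple complex algebraic group of rank $r$, with simple roots $\alpha_i$, fundamental weights $\omega_i$, Weyl group $W$, and longest element $w_0$. The small quantum cohomology ring $\cQ=QH^*(G/B;\R)$ is free over $\R[q]=\R[q_1,\ldots,q_r]$ with basis $\{\sigma_w\}_{w\in W}$. It is graded by $\deg\sigma_w=\ell(w)$ and $\deg q_i=2$, and $\cQ/(q_1,\ldots,q_r)=H^*(G/B)$. Write $D_i=\sigma_{s_i}$. For $d=\sum d_i\alpha_i^\vee$, write $q^d=\prod q_i^{d_i}$ and $\hgt d=\sum d_i$. The \emph{quantum Chevalley formula} of Peterson \cite[Theorem 10.1]{FW04} states that
\begin{equation} \label{chevalley}
D_i\sigma_w=\sum_{\ell(ws_\alpha)=\ell(w)+1}\langle\omega_i,\alpha^\vee\rangle\,\sigma_{ws_\alpha}+\sum_{\ell(ws_\alpha)=\ell(w)+1-2\hgt\alpha^\vee}\langle\omega_i,\alpha^\vee\rangle\,q^{\alpha^\vee}\sigma_{ws_\alpha},
\end{equation}
where $\alpha$ ranges over positive roots.

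\medskip

Let $\cL=\cQ[q_1^{-1},\ldots,q_r^{-1}]$, with real basis $\Omega=\{q^d\sigma_w\}$. For $t \in \cL$, let $\int t$ denote the real coefficient of $q^0\sigma_{w_0}$ in $t$. Poincar\'e duality, which holds unchanged in the quantum ring, says that
\begin{equation} \label{duality}
\text{the coefficient of }q^d\sigma_w\text{ in }t\text{ equals }\textstyle\int q^{-d}\sigma_{w_0w}\,t.
\end{equation}

\begin{theorem}[Lam and Shimozono \cite{LS12}] \label{ls}
For $G=SL_{k+1}$, there is a ring isomorphism $\Phi\colon\cL\to\Lambda_k[R_1^{-1},\ldots,R_k^{-1}]$ with
$$\Phi(D_l)=\frac{R'_l}{R_l},\qquad\Phi(q_l)=\frac{R_{l-1}R_{l+1}}{R_l^2},\qquad\Phi(\sigma_w)=\frac{s^{(k)}_{\lambda(w)}}{\prod_{l\,:\,ws_l<w}R_l},$$
where $\lambda(w)$ is a certain $k$-irreducible partition. \qed
\end{theorem}

Thus $\Phi$ negates degrees, and it maps $\Omega$ onto the basis $\{R^ms_\lambda^{(k)}\}$, where $m\in\Z^k$ and $\lambda$ is $k$-irreducible. Comparing degrees gives $\lambda(w_0)=\kappa$.

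\section{The uniqueness theorems} \label{results}

\begin{theorem} \label{kschur}
Let $\cB$ be a homogeneous basis of $\Lambda_k$ such that
\begin{itemize}
\item[(a)] $R_lb\in\cB$ for all $b\in\cB$ and $1\le l\le k$;
\item[(b)] the structure constants of $\cB$ are nonnegative.
\end{itemize}
Then $\cB=\{\eps^{|\lambda|}c_\lambda s^{(k)}_\lambda\}$ for a sign $\eps$ and positive numbers $c_\lambda$. In particular, if the elements of $\cB$ are monic, they are the $k$-Schur functions.
\end{theorem}

\begin{theorem} \label{flags}
Every homogeneous $\R[q]$-basis of $QH^*(G/B;\R)$ with nonnegative structure constants has the form $\{\eps^{\ell(w)}c_w\sigma_w\}$ for a sign $\eps$ and positive numbers $c_w$.
\end{theorem}

The freedom in Theorem \ref{flags} cannot be removed, since neither positive rescaling nor the automorphism $t\mapsto(-1)^{\deg t}t$ affects positivity. Fixing the classical limit removes it. In type A, the following is the conjecture of Fomin, Gelfand, and Postnikov.

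\begin{corollary} \label{fgp}
If $\{\tau_w\}$ is a homogeneous $\R[q]$-basis of $QH^*(G/B;\R)$ with nonnegative structure constants, and $\tau_w\equiv\sigma_w$ modulo $(q_1,\ldots,q_r)$ for all $w$, then $\tau_w=\sigma_w$ for all $w$. \qed
\end{corollary}

The next theorem is the conjecture of Buch and Wang in type A.

\begin{theorem} \label{partial}
The statement of Corollary \ref{fgp} holds with $G/B$ replaced by any partial flag variety of type A.
\end{theorem}

\section{Descent filtrations} \label{filtrations}

Fix $j$, $1\le j\le r$. Let $\delta_j(w)$ be $1$ if $ws_j<w$ and $0$ otherwise. Following \cite{LL12}, define
$$f_j(q^d\sigma_w)=\delta_j(w)+\langle\alpha_j,d\rangle.$$
Let $F^j_s\subseteq\cL$ be the span of the elements of $\Omega$ with $f_j\le s$. Define a linear operator $T_j$ on $\cL$ by
$$T_j(q^d\sigma_w)=q_j^{\delta_j(w)}q^d\sigma_{ws_j}.$$
It permutes $\Omega$, raises $f_j$ by exactly $1$, and satisfies $T_j^2=q_j$.

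\begin{remark}
For $G=SL_{k+1}$, Theorem \ref{ls} shows that $-f_j$ is the exponent of $R_j$. So for a $k$-Schur function, $-f_j$ is the $j$-th diagonal entry of the quotient table of \cite{Kon15}.
\end{remark}

The next lemma is a special case of the results of Leung and Li. We include a direct proof.

\begin{lemma} \label{filtered}
The operators $D_i$ for $i\ne j$, and the operator $D_j-T_j$, preserve each $F^j_s$.
\end{lemma}
\begin{proof}
The terms of \eqref{chevalley} with $\alpha=\alpha_j$ contribute $T_j\sigma_w$ if $i=j$, and nothing otherwise. Let $\alpha\ne\alpha_j$ and $x=ws_\alpha$. We show that the corresponding term has $f_j\le\delta_j(w)$.

Suppose that $\ell(x)=\ell(w)+1$. If $\delta_j(x)=1$ and $\delta_j(w)=0$, the lifting property of the Bruhat order gives $ws_j\le x$, so $x=ws_j$, a contradiction. Hence $\delta_j(x)\le\delta_j(w)$.

Suppose that $\ell(x)=\ell(w)+1-2\hgt\alpha^\vee$. Put $m=\langle\alpha_j,\alpha^\vee\rangle$ and $\beta=s_j\alpha$. Then $\beta$ is a positive root, $\hgt\beta^\vee=\hgt\alpha^\vee-m$, and $xs_j=ws_js_\beta$. Recall that $\ell(s_\beta)\le2\hgt\beta^\vee-1$. (The positive roots $\gamma$ with $s_\beta\gamma<0$ add up to $(\hgt\beta^\vee)\beta$. Each has $\langle\gamma,\beta^\vee\rangle\ge1$, and $\beta$ is one of them.) Therefore
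$$\ell(x)+1-2\delta_j(x)=\ell(xs_j)\ge\ell(ws_j)-2\hgt\beta^\vee+1=\ell(x)+1-2\delta_j(w)+2m,$$
that is, $\delta_j(x)+m\le\delta_j(w)$.
\end{proof}

A \emph{monomial} is an element $M=q^dD_1^{m_1}\cdots D_r^{m_r}$ of $\cL$ with all $m_i\ge0$. Its \emph{$j$-weight} is $m_j+\langle\alpha_j,d\rangle$. By Lemma \ref{filtered}, a monomial of $j$-weight at most $e$ maps $F^j_s$ into $F^j_{s+e}$. In particular, it lies in $F^j_e$.

\begin{lemma} \label{span}
The class $\sigma_w$ is a linear combination of monomials with $d\ge0$, of degree $\ell(w)$, and of $j$-weight at most $\delta_j(w)$.
\end{lemma}
\begin{proof}
The ring $H^*(G/B)$ is the quotient of $\R[\omega_1,\ldots,\omega_r]$ by the $W$-invariants of positive degree, with $\omega_i$ mapping to $D_i$. The $\sigma_w$ with $\delta_j(w)=0$ span its $s_j$-invariant subring \cite{BGG73}. This subring is generated by $\alpha_j^2$ and the $\omega_i$ with $i\ne j$. These $\omega_i$ span the orthogonal complement of $\alpha_j$, so the invariant quadratic form expresses $\alpha_j^2$ in terms of them. Hence the $D_i$ with $i\ne j$ generate the subring.

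We use induction on $\ell(w)$, and for each length we first treat the case $\delta_j(w)=0$. In that case, choose a homogeneous polynomial in the $D_i$, $i\ne j$, that equals $\sigma_w$ in $H^*(G/B)$. Its value in $\cQ$ lies in $F^j_0$ and is $\sigma_w$ plus a combination of elements $q^d\sigma_x$ with $d>0$ and $\ell(x)<\ell(w)$. By induction, each of these is a combination of monomials of $j$-weight at most $f_j(q^d\sigma_x)\le0$.

If $\delta_j(w)=1$, then $D_j\sigma_{ws_j}-\sigma_w\in F^j_0$ by Lemma \ref{filtered}. Each term $q^d\sigma_x$ of this difference has either $\ell(x)<\ell(w)$, or $d=0$, $\ell(x)=\ell(w)$, and $\delta_j(x)=0$. These terms and $\sigma_{ws_j}$ have already been treated.
\end{proof}

Let $\cQ_m$ be the homogeneous component of $\cQ$ of degree $m$. Call a real basis of $\cL$ \emph{admissible} if the vector $1$, the functional $\int$, and the operators of multiplication by $q_i$, $q_i^{-1}$, and $D_i$ are all one-signed with respect to it.

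\begin{proposition} \label{compatible}
For an admissible basis, all $F^j_s$ and all $\cQ_m$ are coordinate subspaces.
\end{proposition}
\begin{proof}
For every monomial $M$, the vector $M$ and the functional $\varphi_M(t)=\int Mt$ are one-signed. Let $U$ be $F^j_s$ or $\cQ_m$. By Lemma \ref{span}, $U$ is spanned by monomials. It is also spanned by a subset of $\Omega$. By Lemma \ref{coordinate}, it suffices to show that if $q^d\sigma_w\notin U$, then the functional ``coefficient of $q^d\sigma_w$'' is a combination of functionals $\varphi_M$ that vanish on $U$.

By \eqref{duality} and Lemma \ref{span} applied to $w_0w$, this functional is a combination of $\varphi_M$ with $M=q^{e-d}D_1^{m_1}\cdots D_r^{m_r}$, where $e\ge0$, where $\deg M=\ell(w_0)-\deg q^d\sigma_w$, and where the $j$-weight of $M$ is at most
$$\delta_j(w_0w)-\langle\alpha_j,d\rangle=1-f_j(q^d\sigma_w).$$
If $U=F_s^j$, this bound is at most $-s$. So $MU\subseteq F^j_0$, and $\int$ vanishes on $F^j_0$ because $f_j(\sigma_{w_0})=1$. If $U=\cQ_m$, then either $\deg q^d\sigma_w\ne m$, and $\varphi_M$ vanishes on $U$ for degree reasons, or some $d_i$ is negative, and every term of an element of $MU$ has a positive power of $q_i$.
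\end{proof}

\begin{example}
For $G=SL_3$, the values of $f_1$ on $q_2$, $\sigma_{s_1s_2}$, $\sigma_{s_2s_1}$, $q_1$ are $-1,0,1,2$. The corresponding flag in $\cQ_2$ is spanned successively by the monomials
$$q_2,\qquad D_2^2=\sigma_{s_1s_2}+q_2,\qquad D_1D_2=\sigma_{s_1s_2}+\sigma_{s_2s_1},\qquad D_1^2=\sigma_{s_2s_1}+q_1.$$
The function $f_2$ gives the opposite flag. Up to scaling, only one basis of $\cQ_2$ is compatible with both.
\end{example}

\section{Rigidity of the Schubert basis} \label{rigidity}

\begin{theorem} \label{core}
Every admissible basis $\cB$ of $\cL$ is proportional to $\Omega$.
\end{theorem}
\begin{proof}
By Lemma \ref{monomial}, each $q^d$ permutes $\cB$ up to scalars. By Proposition \ref{compatible}, $\cB_m=\cB\cap\cQ_m$ is a basis of $\cQ_m$. So it is enough to prove that $\cB_m$ is proportional to $\Omega_m=\Omega\cap\cQ_m$ for every $m$.

For $b\in\cB$, let $f_j(b)$ be the least $s$ with $b\in F^j_s$, and let $L_j(b)$ be the sum of the terms with $f_j=f_j(b)$ in the $\Omega$-expansion of $b$. Since the $F^j_s$ are coordinate subspaces, the elements $L_j(b)$, $b\in\cB$, form a basis $L_j(\cB)$ of $\cL$. If $D_jb=\sum c_{b'}b'$, then Lemma \ref{filtered} gives
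$$T_jL_j(b)=\sum_{f_j(b')=f_j(b)+1}c_{b'}L_j(b').$$
Hence $T_j$ is one-signed with respect to $L_j(\cB)$. So is $q_j^{-1}$, and therefore so is $T_j^{-1}=q_j^{-1}T_j$. By Lemma \ref{monomial}, $T_j$ permutes $L_j(\cB)$ up to scalars.

We now use induction on $m$. The case $m=0$ is clear, so let $m>0$. We claim:
\begin{equation} \label{claim}
\text{if $\xi\in\Omega_m$ and $f_j(\xi)\ge1$, then $\xi$ is a multiple of an element of $L_j(\cB)$.}
\end{equation}
Write $\xi=q^d\sigma_w$. If $\delta_j(w)=1$, then $T_j^{-1}\xi=q^d\sigma_{ws_j}$. Otherwise $\langle\alpha_j,d\rangle\ge1$, which forces $d_j\ge1$, and $T_j^{-1}\xi=q_j^{-1}q^d\sigma_{ws_j}$. In both cases $T_j^{-1}\xi\in\Omega_{m-1}$. By induction, it is a multiple of some $b\in\cB$, and clearly $L_j(b)=b$. Applying $T_j$ proves \eqref{claim}.

Take any $\xi=q^d\sigma_w\in\Omega_m$. There is a $j$ with $f_j(\xi)\ge1$. Indeed, if $d=0$, then $w$ has a descent, and if $d>0$, then some $\langle\alpha_j,d\rangle$ is positive because the invariant form is positive definite. Suppose that $\xi$ occurs in $b\in\cB_m$. Then $f_j(b)\ge1$. By \eqref{claim} and the linear independence of $L_j(\cB)$, the element $L_j(b)$ is a multiple of a single $\xi'\in\Omega_m$.

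We show that $\xi'=\xi$. If $f_j(b)=1$, then $\xi$ occurs in $L_j(b)$, so $\xi'=\xi$. If $f_j(b)\ge2$, then $\xi'=q^e\sigma_x$ with $e\ne0$, so $\ell(x)<m$. By induction, $\xi'$ is a multiple of some $b'\in\cB$. Then $L_j(b')$ and $L_j(b)$ are proportional, so $b=b'$, and again $\xi'=\xi$.

It follows that $\xi$ occurs in at most one element of $\cB_m$. The elements of $\cB_m$ thus have pairwise disjoint nonempty supports in $\Omega_m$. Since $|\cB_m|=|\Omega_m|$, each support is a single element.
\end{proof}

\begin{corollary} \label{monk}
A homogeneous $\R[q]$-basis of $\cQ$ in which multiplication by each $D_i$ is one-signed is proportional to the Schubert basis.
\end{corollary}
\begin{proof}
Let $\tau$ range over the basis. The degrees of the $\tau$ are the numbers $\ell(w)$, with multiplicity. So $1$ is a multiple of a basis element, one basis element has degree $\ell(w_0)$, and the others have smaller degree. Hence $\int$ is nonzero on exactly one element of $\{q^d\tau\}$, and this basis of $\cL$ is admissible.
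\end{proof}

This already implies Corollary \ref{fgp}, because there $\tau_{s_i}=D_i$ for degree reasons. For Theorem \ref{flags}, we first have to locate the divisors.

\begin{proof}[Proof of Theorem \ref{flags}]
The basis element of degree $0$ is $\tau_0=c\cdot1$, and $c>0$ because $\tau_0^2=c\tau_0$. The basis elements $y_1,\ldots,y_r$ of degree $1$ form a basis of the span of the $D_i$.

Fix $j$, and let $A$ be the finite-dimensional algebra obtained by setting $q_j=1$ and $q_i=0$ for $i\ne j$. Let $y=\sum a_iD_i$. The only quantum terms of \eqref{chevalley} that survive in $A$ have $\alpha=\alpha_j$. So $y$ acts on the Schubert basis of $A$ as $a_jT_j$ plus classical terms with $\alpha\ne\alpha_j$. The operator $T_j$ preserves $\ell(w)-\delta_j(w)$ and has square $1$. The other terms increase $\ell(w)-\delta_j(w)$, by Lemma \ref{filtered}. Therefore all eigenvalues of $y$ on $A$ lie in $\{a_j,-a_j\}$.

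Suppose that two different elements $y_a$ and $y_b$ both involve $D_j$. Then both are invertible in $A$. Consider the directed graph of the nonnegative matrix of $Y=y_1+\cdots+y_r$ in the given basis of $A$. It has edges from $\tau_0$ to $y_a$ and to $y_b$. By the Cayley-Hamilton theorem, $\tau_0$ occurs in a positive power of $y_a$, so there is a path from $y_a$ to $\tau_0$, and likewise for $y_b$. The strongly connected component of $\tau_0$ gives an irreducible diagonal block of $Y$ of size at least $3$. But the eigenvalues of $Y$ take at most two values, of equal modulus. This contradicts the Perron-Frobenius theorem.

So each $D_j$ occurs in at most one $y_a$, which means that the $y_a$ are multiples of the $D_i$. By Corollary \ref{monk}, the basis is $\{a_w\sigma_w\}$ for nonzero numbers $a_w$, and it remains to find their signs. If $i$ and $j$ are adjacent in the Dynkin diagram, then $\sigma_{s_js_i}$ occurs with a positive coefficient in both $D_i^2$ and $D_iD_j$. Hence all $a_{s_i}$ have the same sign $\eps$. Since $\sigma_w$ occurs with a positive coefficient in $D_i\sigma_{ws_i}$ when $ws_i<w$, the sign of $a_w$ is $\eps^{\ell(w)}$.
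\end{proof}

\section{An application: characterizing $k$-Schur functions} \label{application}

Let $\cB$ be a homogeneous basis of $\Lambda_k$ that satisfies condition (a) of Theorem \ref{kschur}. Let $\cB_0$ consist of the elements of $\cB$ that are not in $R_l\cB$ for any $l$. It maps to a basis of $\Lambda_k/(R_1,\ldots,R_k)$. Since $\Lambda_k$ is a graded free module over $\R[R_1,\ldots,R_k]$, the set $\cB_0$ is a basis of this module, with the same degrees as the $k$-irreducible $k$-Schur functions. Consequently $\cB=\{R^mb\colon m\ge0,\ b\in\cB_0\}$.

\begin{proposition} \label{almost}
If multiplication by each $R'_l$ is one-signed with respect to $\cB$, then $\cB$ is proportional to the basis of $k$-Schur functions.
\end{proposition}
\begin{proof}
Use $\Phi$ to regard $\widetilde\cB=\{R^mb\colon m\in\Z^k,\ b\in\cB_0\}$ as a basis of $\cL$. The $q_l^{\pm1}$ permute it, and $1$ and the operators $D_l=R'_l/R_l$ are one-signed. The functional $\int$ is the coefficient of $s_\kappa^{(k)}/(R_1\cdots R_k)$. Exactly one element of $\cB_0$ has degree $|\kappa|$, and the others have smaller degree, so $\int$ is nonzero on exactly one element of $\widetilde\cB$. By Theorem \ref{core}, $\widetilde\cB$ is proportional to $\{R^ms^{(k)}_\lambda\}$. Now intersect both bases with $\Lambda_k$.
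\end{proof}

In other words, the rectangle rule, together with the mere absence of signs in the rule for almost-$k$-rectangles \cite[Proposition 8.1]{Kon15}, determines every $k$-Schur function. To prove Theorem \ref{kschur}, we show that nonnegativity forces $R'_l$ to be a multiple of a basis element.

\medskip

Put $n=k+1$. View $\Lambda_k$ as a ring of functions on the space $\mathbb C^k$ of truncated series $H(t)=1+h_1t+\cdots+h_kt^k$. The next two lemmas are proved in Section \ref{proofs}.

\begin{lemma} \label{pade}
For $1\le j<k$, the variety $V_j=\{R_j=R_{j+1}=0\}$ is the closure of the set of truncations of series $P/Q$, where $P(0)=Q(0)=1$, $\deg P\le j-1$, and $\deg Q\le n-j-2$. In particular, it is irreducible.
\end{lemma}

\begin{lemma} \label{radical}
Let $C$ be a commutative algebra over a real polynomial ring, with a finite basis whose structure constants are nonnegative. If the nilradical of $C$ is a prime ideal, then it is spanned by basis elements.
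\end{lemma}

\begin{proof}[Proof of Theorem \ref{kschur}]
Apply Lemma \ref{radical} to $\Lambda_k/(R_j,R_{j+1})$, with the basis $\cB_0$ over the ring generated by the other rectangles. By Lemma \ref{pade}, the hypothesis holds. So the ideal $I_j$ of elements of $\Lambda_k$ that vanish on $V_j$ is a coordinate subspace for $\cB$.

Fix $j$, $1\le j\le k$, and put $a=j-1$ and $b=n-j-1$. Define a homomorphism $\psi$ from symmetric functions to $\R[x_1,\ldots,x_b,z_1,\ldots,z_a]$ by
$$\sum_{m \geq 0}\psi(h_m)t^m=\frac{\prod_l(1+z_lt)}{\prod_i(1-x_it)}.$$
We recall two results of Berele and Regev \cite[\S 6]{BR87}. The kernel of $\psi$ is spanned by the $s_\lambda$ for which $\lambda$ contains the rectangle $(a+1)^{b+1}$. If $\lambda$ consists of the rectangle $a^b$, a partition $\mu$ to its right, and a partition $\nu$ below it, then $\psi(s_\lambda)=\Delta\, s_\mu(x)s_{\nu'}(z)$, where $\Delta=\prod_{i,l}(x_i+z_l)$. With $X=\prod x_i$ and $Z=\prod z_l$, we get
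$$\psi(R_j)=0,\qquad\psi(R_{j+1})=\Delta X^2,\qquad\psi(R_{j-1})=\Delta Z^2,\qquad\psi(R'_j)=\Delta XZ.$$
By Lemma \ref{pade}, the last formula shows that $R'_j\in I_j$ if $j<k$, and that $R_j'\in I_{j-1}$ if $j>1$.

Let $\beta\in\cB$ occur in $R'_j$. If $j<k$, then $\beta\in I_j$. So $\psi(\beta)$ vanishes wherever $\psi(R_{j+1})$ does, and it is divisible by the squarefree polynomial $\Delta X$. This also holds for $j=k$, when $\Delta X=1$. In the same way, $\psi(\beta)$ is divisible by $\Delta Z$. Hence it is divisible by $\psi(R'_j)$, which has the same degree. This degree is $(a+1)(b+1)-1$, in which $\psi$ is injective. So $\beta$ is a multiple of $R'_j$.

By condition (b), multiplication by $R'_j$ is one-signed, and Proposition \ref{almost} applies. For the signs, let $\tau_w$ be the element of $\widetilde\cB$ that is a multiple of $\sigma_w$. Then $\widetilde\cB=\{q^d\tau_w\}$, and $\{\tau_w\}$ satisfies the hypothesis of Theorem \ref{flags}. Finally, if $\Phi(q^d\sigma_w)=s_\lambda^{(k)}$, then $|\lambda|\equiv\ell(w)\pmod2$.
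\end{proof}

\begin{example}
For $k=3$, we have $I_1=(e_2,e_3)$ and $I_2=(h_2,h_3)$. Their components of degree $3$ are spanned by $s_{21},s_{111}$ and by $s_{21},s_3$. The intersection is spanned by $R'_2=s_{21}$. This explains why the attempt in Example \ref{ex1} cannot be repaired.
\end{example}

\section{Partial flag varieties} \label{sec:partial}

Let $X$ be the variety of flags of subspaces of dimensions $n_1<\cdots<n_r$ in $\mathbb C^n$, and put $n_0=0$ and $n_{r+1}=n$. In $QH^*(X)$, we have $\deg q_i=n_{i+1}-n_{i-1}$. Schubert classes are indexed by words $u=u_1\cdots u_n$ with $n_i-n_{i-1}$ letters equal to $i$, for $1\le i\le r+1$. The degree $\ell(u)$ of $\sigma_u$ is the number of pairs $p<p'$ with $u_p>u_{p'}$. Let $\lev_a(u)\le\ell(u)$ be the number of pairs $p<p'$ with $u_p>a\ge u_{p'}$.

\medskip

Write $u^+=u_nu_1\cdots u_{n-1}$. The \emph{Seidel class} is $S=\sigma_v$, where $v$ is obtained by applying this rotation to the increasing word. We have $\ell(v)=n_r$ and $\lev_a(v)=n_a$. By \cite{Bel04} (see \cite{Pos01} for complete flags),
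\begin{equation} \label{seidel}
S\sigma_u=q^{e(u)}\sigma_{u^+},\qquad\text{where }q^{e(u)}=\prod_{u_n\le l\le r}q_l.
\end{equation}

Let $\{\tau_u\}$ be a basis as in Theorem \ref{partial}. The following lemma is proved in Section \ref{proofs}.

\begin{lemma} \label{level}
If $q^d\sigma_x$ occurs in $\tau_u$ and $d_a=0$, then $\lev_a(x)\ge\lev_a(u)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{partial}]
We first show that $\tau_v=S$. Suppose that $q^d\sigma_x$ occurs in $\tau_v$ with $d\ne0$. Let $a$ be the largest index with $d_a=0$, or $0$ if there is none. Then $\ell(x)\ge n_a$, by Lemma \ref{level} if $a>0$. If $a=r$, the degree of $q^d\sigma_x$ exceeds $n_r$. If $a<r$, this degree is at least
$$n_a+\sum_{i>a}(n_{i+1}-n_{i-1})=n+n_r-n_{a+1}>n_r.$$
Both cases contradict homogeneity.

So $S$ acts nonnegatively on the basis $\{q^d\tau_u\}$ of $QH^*(X)[q^{-1}]$. By \eqref{seidel}, $S^n=\prod q_l^{n_l}$, so $S^{-1}$ acts nonnegatively too. Lemma \ref{monomial} gives $S\tau_u=c_uq^{e'(u)}\tau_{\pi(u)}$ for a permutation $\pi$ of the words. The term $q^{e(u)}\sigma_{u^+}$ occurs in $S\tau_u$ with coefficient $1$, so $e(u)\ge e'(u)$. Computing the determinant of $S$ in both bases gives $\sum_ue(u)=\sum_ue'(u)$. Hence $e'=e$, and then $S\tau_u=q^{e(u)}\tau_{u^+}$.

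Now suppose that $q^d\sigma_x$ occurs in $\tau_u$. For $0\le p\le n$, let $A^u_l(p)$ be the number of $p'>p$ with $u_{p'}\le l$, and define
$$\theta_l(p)=d_l+A^x_l(p)-A^u_l(p)\qquad(0\le l\le r+1),$$
where $d_0=d_{r+1}=0$. Note that $\theta_0=\theta_{r+1}=0$ and $\theta_l(0)=\theta_l(n)=d_l$. The element $S^{n-p}\tau_u$ is divisible by $\prod_{l=1}^rq_l^{A^u_l(p)}$, and it contains the term $S^{n-p}q^d\sigma_x$. Therefore $\theta_l(p)\ge0$ for all $l$ and $p$.

Let $N(u,x)$ be the number of pairs $p<p'$ with $u_p>x_{p'}$. Counting by $p$ in the first formula and by $p'$ in the second, we get
$$N(u,x)-\ell(u)=\sum_p\big(\theta_{u_p-1}(p)-d_{u_p-1}\big),\qquad\ell(x)-N(u,x)=\sum_p\big(\theta_{x_p}(p-1)-d_{x_p}\big).$$
Since $\sum_p(d_{u_p-1}+d_{x_p})=\sum_ld_l(n_{l+1}-n_{l-1})=\deg q^d$, homogeneity gives
\begin{equation} \label{heights}
0=\ell(x)+\deg q^d-\ell(u)=\sum_{p=1}^n\big(\theta_{u_p-1}(p)+\theta_{x_p}(p-1)\big).
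\end{equation}

Suppose that some $\theta_l$ is not identically zero, and take the smallest such $l$. If $\theta_l$ is constant, choose $p$ with $x_p=l$. Otherwise, choose $p$ with $\theta_l(p-1)>\theta_l(p)$, which means that $x_p\le l<u_p$. As $\theta_{l-1}=0$, the letters smaller than $l$ occupy the same positions in $x$ and in $u$, so again $x_p=l$. In both cases $\theta_{x_p}(p-1)>0$, which contradicts \eqref{heights}. Thus $d=0$, and $\tau_u=\sigma_u$.
\end{proof}

\section{Further remarks and open problems} \label{further}

\subsection{Other flag varieties}

Theorem \ref{flags} holds in all Lie types, but for general $G/P$ some restriction, such as the one made in \cite{BW21}, is needed. The three-dimensional quadric has Schubert basis $1,h,l,p$, with
$$h^2=2l,\quad hl=p+q,\quad hp=qh,\quad l^2=qh,\quad lp=ql,\quad p^2=q^2.$$
Replacing $p$ by $p+aq$ preserves nonnegativity for $0\le a\le1$.

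\begin{problem}
Prove the conjecture of Buch and Wang for the remaining partial flag varieties of types D and E.
\end{problem}

\subsection{Toward a $k$-Littlewood-Richardson rule}

Theorem \ref{kschur} changes what has to be checked about a proposed rule. Suppose that nonnegative numbers, defined for instance by conditions on residue tables, are the structure constants of \emph{some} monic homogeneous basis of $\Lambda_k$ that is closed under multiplication by rectangles. Then they are the $k$-Littlewood-Richardson coefficients, and no comparison with any definition of $k$-Schur functions is needed.

\begin{problem}
Construct such a basis combinatorially, together with its multiplication table.
\end{problem}

\section{Proofs} \label{proofs}

It remains to prove the three lemmas used in Sections \ref{application} and \ref{sec:partial}.

\begin{proof}[Proof of Lemma \ref{pade}]
By the Jacobi-Trudi identity, $R_l$ is the determinant of the linear map that sends a polynomial $Q$ of degree less than $n-l$ to the coefficients of $t^l,\ldots,t^{n-1}$ in $QH$. So $R_l=0$ if and only if $QH\equiv P\pmod{t^n}$ for nonzero polynomials with $\deg P<l$ and $\deg Q<n-l$. (The polynomial $P$ is nonzero because $H$ is invertible.)

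Let $H\in V_j$, and let $(P,Q)$ and $(P',Q')$ be such pairs for $l=j$ and $l=j+1$. Then $PQ'-P'Q$ is divisible by $t^n$ and has degree less than $n$, so it is zero. If $\deg Q=n-j-1$, then $\deg Q'<\deg Q$, and hence $\deg P'<\deg P$. So one of the two pairs, which we rename $(P,Q)$, satisfies
$$\deg P\le j-1,\qquad\deg Q\le n-j-2.$$
Conversely, the existence of such a pair implies that $H\in V_j$.

The polynomials $P$ and $Q$ vanish to the same order $s$ at $t=0$. After cancelling $t^s$ and normalizing, we have $H\equiv P_0/Q_0\pmod{t^{n-s}}$, where $P_0(0)=Q_0(0)=1$, $\deg P_0\le j-1-s$, and $\deg Q_0\le n-j-2-s$. The set of such $H$ has dimension at most
$$(j-1-s)+(n-j-2-s)+s=n-3-s.$$
Every component of $V_j$ has dimension at least $k-2=n-3$. So $V_j$ is the closure of the set with $s=0$, which is the image of an affine space.
\end{proof}

\begin{proof}[Proof of Lemma \ref{radical}]
Let $P$ be the polynomial ring and $K$ its field of fractions. Let $I$ be the $P$-span of the nilpotent basis elements. If a basis element $b''$ occurs in $bb'$ and $b^m=0$, then $(b'')^m=0$ by nonnegativity. So $I$ is an ideal, and it is contained in the nilradical. The algebra $C'=C/I$ has prime nilradical, and the remaining basis elements form a $P$-basis of it, with nonnegative structure constants. We have to show that $C'$ is reduced.

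The finite-dimensional algebra $C'_K=C'\otimes_PK$ has prime nilradical, so it is local. Its basis elements are not nilpotent, so they are units. Let $Y$ be their sum. For basis elements $b$ and $b'$, we have $bC'_K=C'_K$, so $b'$ occurs in the product of $b$ with some basis element, and hence in $Yb$. Thus every entry of the matrix of $Y$ is a nonzero polynomial with nonnegative coefficients. When all variables are set to $1$, we get a positive matrix, whose characteristic polynomial has a simple root.

On the other hand, the characteristic polynomial of $Y$ is $g^e$, where $g$ is its characteristic polynomial on the residue field of $C'_K$, and $e$ is the length of $C'_K$. By Gauss's lemma, the coefficients of $g$ lie in $P$, so we can specialize this factorization. It follows that $e=1$. So $C'_K$ is a field, and its subring $C'$ is reduced.
\end{proof}

\begin{proof}[Proof of Lemma \ref{level}]
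Let $Y$ be the Grassmannian of subspaces of dimension $n_a$, and put $N=\dim Y$. Regard $H^*(Y)$, graded by codimension, as a subring of $H^*(X)$, and let $D$ be its hyperplane class. Write $\lev=\lev_a$. We work in $A=QH^*(X)/(q_a)$.

A curve with $d_a=0$ is contracted by $X\to Y$. In a Gromov-Witten invariant of such a degree, a class from $H^*(Y)$ can therefore be moved to another marked point, leaving the fundamental class behind. Such invariants vanish unless $d=0$. So $H^*(Y)$ acts on $A$ by the cup product, extended linearly in $q$.

We recall the Leray-Hirsch decomposition for $X\to Y$. Each $u$ determines a Schubert class $\sigma_{u'}\in H^{\lev(u)}(Y)$ and a Schubert class $\sigma_{u''}$ with $\lev(u'')=0$, and $\sigma_{u'}\sigma_{u''}$ is $\sigma_u$ plus classes of larger level. The map $u\mapsto(u',u'')$ is a bijection onto all such pairs. Hence $A$ is free over $H^*(Y)\otimes\R[q_i\colon i\ne a]$, and
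$$F^p=H^{\ge p}(Y)\,A$$
is the span of the $q^d\sigma_u$ with $\lev(u)\ge p$. Moreover, $\sigma_u$ occurs in $D^{\lev(u)}\sigma_{u''}$, and $D^{N-\lev(u)}\sigma_u\ne0$.

Let $E^p$ be the span in $A$ of the $q^d\tau_u$ with $\lev(u)\ge p$. The lemma follows once we prove that $E^p=F^p$. These spaces have the same finite dimension in every degree, so one inclusion suffices.

Since $\deg q_i\ge2$, the class $D$ is one of the $\tau_u$, and $D\in E^1$. Setting $q=0$ shows that $\tau_u$ occurs in $D^{\lev(u)}\tau_{u''}$ with a coefficient that has positive constant term, and that $D^{N-\lev(u)}\tau_u\ne0$. As $D^{N+1}=0$, nonnegativity gives
$$D^m\tau_u=0\iff m>N-\lev(u).$$
Let $\lev(u)=p$ and $\lev(x)=p'$. For $m\ge0$ with $m>N-p-p'$, we have $D^{m+p}\tau_{u''}\tau_x=0$. By nonnegativity, $D^m$ annihilates every basis element that occurs in $\tau_u\tau_x$. Therefore $E^pE^{p'}\subseteq E^{p+p'}$. Note also that $E^{N+1}=0$.

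We have $E^0=F^0$. Suppose that $E^p=F^p$ and $2p\le N$, and take $t\in E^{p+1}\subseteq F^p$. Then
$$t\cdot H^p(Y)\cdot D^{N-2p}\subseteq E^{p+1}E^pE^{N-2p}=0.$$
By the hard Lefschetz theorem and Poincar\'e duality, the form $(\gamma,\gamma')\mapsto\gamma\gamma'D^{N-2p}$ on $H^p(Y)$ is nondegenerate. Since $A$ is free over $H^*(Y)$, it follows that $t\in F^{p+1}$. This proves that $E^p=F^p$ for $p\le\lfloor N/2\rfloor+1$.

For the remaining $p\le N$, we know that $E^{N+1-p}=F^{N+1-p}$. So $E^p$ is annihilated by $H^{\ge N+1-p}(Y)$, and Poincar\'e duality gives $E^p\subseteq F^p$.
\end{proof}

\end{document}
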